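\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Sums over a random lattice]{On the Gaussian behavior of sums over a random lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Sf$ be the centered sum of a function $f$ over a random lattice of covolume one in $\R^n$. We prove that if $f$ is real, even and of $L^2$-norm one, then
$$d_W\Big(\frac{Sf}{\sqrt2},Z\Big)\le C\Big[n^{-1/5}+\big(\|f\|_4+\|\widehat f\|_4\big)^{4/7}\Big],$$
where $Z$ is standard Gaussian. As $n\to\infty$, this gives a central limit theorem for the number of lattice points in an arbitrary set, up to the optimal exponential rate $(e/2)^n$ for the volume. For balls it gives one for every volume tending to infinity. We also show that the Epstein zeta function of a random lattice is asymptotically Gaussian on its critical line, including at the central point.
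\end{abstract}

\maketitle

\section{Introduction}

The space of lattices of covolume one in $\R^n$ carries a unique $SL_n(\R)$-invariant probability measure, so any quantity attached to a lattice has a distribution. The most basic example is the number of lattice points in a given set, which for a ball is the subject of Gauss's circle problem. A more analytic example is the Epstein zeta function, an eigenfunction of the Laplacian on the space of lattices. Both are built from the centered sums
$$Sf=Sf(L)=\sum_{v\in L\setminus\{0\}}f(v)-\int_{\R^n}f,$$
where $L$ is a random lattice. Since $L=-L$, only the even part of $f$ matters. Our main result says that in high dimensions $Sf$ is close to Gaussian whenever both $f$ and its Fourier transform are spread out.

\begin{thm}\label{main}
There is an absolute constant $C$ such that for all $n\ge3$ and all real even functions $f$ on $\R^n$ with $\|f\|_2=1$,
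$$d_W\Big(\frac{Sf}{\sqrt2},Z\Big)\le C\Big[n^{-1/5}+\big(\|f\|_4+\|\widehat f\|_4\big)^{4/7}\Big].$$
Here $d_W$ is the Wasserstein distance and $Z$ is a standard Gaussian random variable.
\end{thm}

No smoothness or rotational symmetry is required of $f$. Neither of the two norms can be omitted. If $f$ is the indicator of a ball of volume one, then $Sf$ has a Poisson-type limit, and by Poisson summation $S\widehat f$ has the same distribution as $Sf$. We do not expect the exponents to be sharp.

\medskip

The study of these sums in high dimensions began with Rogers, who found a formula for their moments \cite{R55} and obtained the Poisson limit for sets of fixed volume \cite{R56}; see also \cite{So11}. Str\"ombergsson and S\"odergren \cite{SS19} proved a central limit theorem for the number of points in a symmetric set whose volume tends to infinity subexponentially in $n$. Alam, Ghosh and Han \cite{AGH} extended this to affine and congruence lattices, in the same range of volumes. These proofs use the method of moments, which cannot go further. Indeed, it is shown in \cite{SS19} that for balls of volume $e^{cn}$ the $k$th moment has the Gaussian limit only when $c$ is below a threshold $c_k$, and $c_k\to0$.

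Exponentially large volumes are the ones which govern the Epstein zeta function at the center of its critical strip. Its behavior for large $n$ was first studied by Sarnak and Str\"ombergsson \cite{SaSt}, and S\"odergren \cite{So13} found its non-Gaussian limiting distribution to the right of the critical line. The distribution at the center is a motivating problem of \cite{SS19} and \cite{SS22}. It involves volumes as large as $(e/2)^{n/2}$, in $L$ and in the dual lattice simultaneously. To our knowledge this problem, and the central limit theorem for exponentially large volumes, have remained open.

Our approach comes from the work of E.~Meckes \cite{Me} on eigenfunctions of the Laplacian on compact manifolds. She moves a random point a short distance in a random direction, using a flow which preserves the measure. For an eigenfunction the resulting increment has a linear conditional mean. Stein's method then bounds the distance to the Gaussian by the fluctuation of its conditional second moment, which is the squared gradient. For lattices, the advantage of this idea is that it involves only four moments. We make two changes to it. First, $Sf$ is not an eigenfunction, so we follow its heat flow and add up the errors of many small steps, as in Bolthausen's version of Lindeberg's method \cite{Bo}. Second, we move along a unipotent subgroup isomorphic to $\R^{n-1}$, and choose its Euclidean metric, depending on $f$, so that all directions contribute equally. The metric is provided by a lemma of Tyler \cite{Ty} and Forster \cite{Fo}. The resulting criterion, Theorem \ref{field}, is a relative of the fourth moment theorems of Nualart and Peccati \cite{NP} and Ledoux \cite{Le}, but it assumes no chaos structure.

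\bigskip

Section \ref{notation} fixes notation. Section \ref{abstract} proves Theorem \ref{main} and puts it in the form of a Lindeberg condition. Section \ref{counting} applies this to counting lattice points, and Section \ref{epstein} to the Epstein zeta function. The moment estimates are proved in the appendix.

Let $N(A)$ be the number of nonzero points of $L$ in $A$. For general sets the result is as follows.

\begin{thm}\label{sets}
Let $A_n\subset\R^n$ be Borel sets whose volumes satisfy $V_n\to\infty$ and $\limsup V_n^{1/n}<e/2$. Then
$$\frac{N(A_n)-V_n}{\sqrt{V_n+\vol(A_n\cap(-A_n))}}\Longrightarrow Z.$$
\end{thm}

For balls no upper bound on the volume is needed.

\begin{thm}\label{balls}
Let $B_n\subset\R^n$ be balls centered at the origin, with volumes $V_n\to\infty$. Then
$$\frac{N(B_n)-V_n}{\sigma_n}\Longrightarrow Z,\qquad\text{where}\quad
\sigma_n^2=\frac{4V_n}{\pi}\arcsin\Big(\min\Big\{1,\frac e2V_n^{-1/n}\Big\}\Big).$$
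\end{thm}

Thus $\sigma_n^2=2V_n$ for $V_n\le(e/2)^n$, and $\sigma_n^2$ is smaller beyond that point. In particular the constant $e/2$ in Theorem \ref{sets} cannot be increased. When $V_n^{1/n}\to\infty$ one has $\sigma_n^2\sim\frac{2e}{\pi}V_n^{1-1/n}$. The actual variance of $N(B_n)$ is asymptotic to $2V_n$ in all cases; the excess comes from rare lattices whose dual contains a very short vector.

\smallskip

For the second application, let $\omega_n$ be the volume of the unit ball and put $\V(x)=\omega_n|x|^n$. The series
$$\zeta_L(z)=\sum_{v\in L\setminus\{0\}}\V(v)^{-z},\qquad\Re z>1,$$
continues analytically to $\C\setminus\{1\}$. In terms of the classical Epstein zeta function $E(L,s)=\sum_{v\ne0}|v|^{-2s}$, it is $\omega_n^{-z}E(L,nz/2)$. Its critical line is $\Re z=\frac12$.

\begin{thm}\label{zeta}
As $n\to\infty$, the following hold.
\begin{enumerate}
\item The finite-dimensional distributions of $(2n)^{-1/2}\zeta_L\big(\frac12+\frac{it}n\big)$, $t\in\R$, converge to those of $\int_0^{1-\log2}e^{-itu}\,dW_u$, where $W$ is a real Brownian motion. In particular,
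$$\frac{E(L,n/4)}{\sqrt{2(1-\log2)\,n\,\omega_n}}\Longrightarrow Z.$$
\item If $\tau_n$ is any real sequence with $n|\tau_n|\to\infty$, and $Z_1,Z_2$ are independent standard Gaussians, then
$$\frac{\zeta_L(\frac12+i\tau_n)}{\sqrt{U(\tau_n)}}\Longrightarrow Z_1+iZ_2,\qquad\text{where}\quad U(\tau)=n\log\Big(\frac e2\sqrt{1+4\tau^2}\Big).$$
\end{enumerate}
\end{thm}

For example, the central value is positive with probability tending to $\frac12$. The height $\tau_n$ in the second part may grow arbitrarily fast.

\subsection{Notation and Conventions}\label{notation}
The Wasserstein distance is $d_W(X,Y)=\sup|\E\varphi(X)-\E\varphi(Y)|$, the supremum being over $1$-Lipschitz functions $\varphi$. The symbol $\Rightarrow$ denotes convergence in distribution, and $\kappa$ denotes a joint cumulant. The letter $C$ and the constants implied by $O(\cdot)$ are absolute unless otherwise indicated. The Fourier transform is $\F f(\xi)=\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Note that $\V$ maps Lebesgue measure on $\R^n$ to Lebesgue measure on $(0,\infty)$.

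Let $n\ge3$. By Siegel's formula \cite{Si}, $Sf$ is defined almost surely for $f\in L^1$, with
\begin{equation}\label{L1}
\E\,Sf=0,\qquad\E|Sf|\le2\|f\|_1.
\end{equation}
For $f,g\in L^1\cap L^2$, Rogers' formula (see the appendix) gives
\begin{equation}\label{cov}
\E[Sf\,Sg]=\frac12\sum_{a,b}\int f(ax)g(bx)\,dx,
\end{equation}
where the sum is over coprime pairs of nonzero integers. Each integral is at most $|ab|^{-n/2}\|f\|_2\|g\|_2$ in absolute value. Hence $S$ extends by continuity to $L^2(\R^n)$, and for real even $f$,
\begin{equation}\label{L2}
\E(Sf)^2=\big(2+O(2^{-n/2})\big)\|f\|_2^2.
\end{equation}
The dual lattice $L^*$ has the same distribution as $L$. Poisson summation gives
\begin{equation}\label{poisson}
Sf(L)=S\widehat f(L^*)
\end{equation}
for Schwartz functions, and therefore almost surely for each $f\in L^2$.

\section{The main result}\label{abstract}

The applications use Theorem \ref{main} in the following form, in which Lindeberg's condition is imposed on both a function and its Fourier transform.

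\begin{thm}\label{lindeberg}
Let $f_n\in L^2(\R^n)$ be real and even, with $2\|f_n\|_2^2\to s^2<\infty$. Suppose that for every $\delta>0$,
$$\int_{|f_n|>\delta}|f_n|^2+\int_{|\widehat f_n|>\delta}|\widehat f_n|^2\longrightarrow0.$$
Then $Sf_n\Rightarrow sZ$.
\end{thm}

Both theorems rest on a normal approximation theorem for actions of $\R^m$, which does not involve lattices.

\begin{thm}\label{field}
Let $(u_w)_{w\in\R^m}$ be a measurable, measure-preserving action of $\R^m$ on a probability space. Let $F\in L^4$ be real, with mean zero and variance one. Suppose that
\begin{enumerate}
\item $R(w)=\E[F\cdot F\circ u_w]$ is continuous, and $R(sw)\to0$ as $s\to\infty$ for each $w\ne0$;
\item $|\kappa(F\circ u_{w_1},\dots,F\circ u_{w_4})|\le\epsilon$ for all $w_1,\dots,w_4\in\R^m$, where $\epsilon>0$.
\end{enumerate}
Then $d_W(F,Z)\le C(m^{-1/5}+\epsilon^{1/7})$.
\end{thm}

The metric on $\R^m$ will be chosen by the next lemma \cite{Ty,Fo}. We include its short proof.

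\begin{lemma}\label{isotropic}
Let $\mu$ be a probability measure on $\R^m$ which gives mass zero to every hyperplane through the origin. Then there is $A\in SL_m(\R)$ such that
$$\int\frac{(A\eta)(A\eta)^T}{|A\eta|^2}\,d\mu(\eta)=\frac1mI.$$
\end{lemma}

\begin{proof}
Write $\theta=\eta/|\eta|$ and $J(A)=\int\log|A\theta|\,d\mu$. By compactness of the sphere there is $\delta\in(0,1)$ such that $\mu\{|\theta\cdot e|<\delta\}\le\frac1{2m}$ for all unit vectors $e$. Let $A\in SL_m(\R)$ have norm $s\ge1/\delta$, attained at the unit vector $e$. Then $|A\theta|\ge s|\theta\cdot e|$ and $|A\theta|\ge s^{1-m}$, so
$$J(A)\ge\Big(1-\frac1{2m}\Big)\log(\delta s)-\frac{m-1}{2m}\log s\ge\frac12\log s+\log\delta.$$
Thus $J$ attains its minimum at some $A$. Differentiating $J(e^{tH}A)$ at $t=0$ shows that the matrix in the statement is orthogonal to every traceless $H$. It is therefore scalar, and its trace is one.
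\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
Put $K=\lfloor\min(m^{1/2},\epsilon^{-1/3})\rfloor$. We may assume $K\ge2$, since $d_W(F,Z)\le2$.

By Bochner's theorem, $R(w)=\int e^{i\eta\cdot w}d\mu(\eta)$ for a symmetric probability measure $\mu$. For $w\neq0$,
$$\mu\{\eta\cdot w=0\}=\lim_{T\to\infty}\frac1T\int_0^TR(sw)\,ds=0.$$
Replacing $u_w$ by $u_{A^Tw}$ preserves the hypotheses and replaces $\mu$ by its image under $A$. By Lemma \ref{isotropic} we may therefore assume, with $\theta=\eta/|\eta|$, that
\begin{equation}\label{iso}
\int(\theta\cdot e)^2\,d\mu(\eta)=\frac1m\qquad\text{for every unit vector }e.
\end{equation}

For a finite signed measure $\alpha$ on $\R^m$, let $F^\alpha=\int F\circ u_w\,d\alpha(w)$. We call $\check\alpha(\eta)=\int e^{i\eta\cdot w}d\alpha(w)$ the multiplier of $F^\alpha$. By multilinearity,
\begin{equation}\label{multi}
\E[F^\alpha F^\beta]=\int\check\alpha\,\overline{\check\beta}\,d\mu,\qquad
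|\kappa(F^{\alpha_1},\dots,F^{\alpha_4})|\le\epsilon\prod_{i=1}^4|\alpha_i|(\R^m).
\end{equation}
Let $F_t=F^\alpha$, where $\alpha$ is the centered Gaussian measure with covariance $tI$. Then $\var F_t=\int e^{-t|\eta|^2}d\mu$ decreases continuously from $1$ to $0$. Choose $0=t_0<t_1<\dots<t_{K-1}$ such that $\var F_{t_k}=1-k/K$.

\medskip

Fix $k\le K-2$ and let $h=t_{k+1}-t_k$. Let $X$ be a random point of the probability space, and let $b$ be an independent centered Gaussian vector with covariance $hI$. Then $(X,u_bX)$ is an exchangeable pair. Define
$$\Delta_w=F_{t_k}(u_wX)-F_{t_{k+1}}(X),\qquad\Delta=\Delta_b.$$
We claim that
\begin{equation}\label{three}
\E[\Delta\mid X]=0,\qquad
\E\Big|\E[\Delta^2\mid X]-\frac1K\Big|\le CK^{-3/2},\qquad
\E|\Delta|^3\le CK^{-3/2}.
\end{equation}
These play the role of the three hypotheses of the exchangeable pair theorem in \cite{Me}. The first is the semigroup property of Gaussian measures.

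For the other two, note that $\Delta_w=F^\alpha(X)$ for a measure $\alpha$ of total variation at most $2$. Its multiplier is $e^{-t_k|\eta|^2/2}g_w(\eta)$, where
$$g_w(\eta)=e^{i\eta\cdot w}-e^{-h|\eta|^2/2}.$$
By \eqref{multi}, the fourth joint cumulants of the $\Delta_w$ are at most $16\epsilon$ in absolute value, and
$$c(w,w'):=\E[\Delta_w\Delta_{w'}]=\int e^{-t_k|\eta|^2}g_w\overline{g_{w'}}\,d\mu.$$
Let $p(\eta)=e^{-t_k|\eta|^2}(1-e^{-h|\eta|^2})$. Then $0\le p\le1$ and $\E\Delta^2=\int p\,d\mu=1/K$.

For centered random variables, the covariance of $Y^2$ and $Y'^2$ equals $2(\E YY')^2+\kappa(Y,Y,Y',Y')$. So if $b'$ is an independent copy of $b$,
\begin{equation}\label{varQ}
\var\big(\E[\Delta^2\mid X]\big)\le2\,\E\,c(b,b')^2+16\epsilon.
\end{equation}
Moreover,
$$\E\,c(b,b')^2=\iint e^{-t_k(|\eta|^2+|\eta'|^2)}\big|\E\,g_b(\eta)\overline{g_b(\eta')}\big|^2\,d\mu(\eta)\,d\mu(\eta').$$
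With $a=h|\eta|^2$ and $a'=h|\eta'|^2$, the inner expectation is $e^{-(a+a')/2}(e^{h\eta\cdot\eta'}-1)$. By the Cauchy--Schwarz inequality,
$$|e^{h\eta\cdot\eta'}-1|\le|\theta\cdot\theta'|\sum_{j\ge1}\frac{(aa')^{j/2}}{j!}\le|\theta\cdot\theta'|\sqrt{(e^a-1)(e^{a'}-1)}.$$
Using $p(\eta')\le1$ and \eqref{iso}, we obtain
$$\E\,c(b,b')^2\le\iint(\theta\cdot\theta')^2p(\eta)p(\eta')\,d\mu(\eta)\,d\mu(\eta')\le\frac1{mK}.$$
Since $m\ge K^2$ and $\epsilon\le K^{-3}$, the right side of \eqref{varQ} is at most $18K^{-3}$. This proves the second statement in \eqref{three}.

Next, $g_b(\eta)$ is the centered version of $e^{i\eta\cdot b}-1$, whose modulus is at most $\min(2,|\eta\cdot b|)$. Hence $(\E|g_b(\eta)|^4)^{1/2}\le C\min(1,a)\le C(1-e^{-a})$. Minkowski's inequality gives $(\E\,c(b,b)^2)^{1/2}\le C\int p\,d\mu=C/K$, and so
$$\E\Delta^4\le3\,\E\,c(b,b)^2+16\epsilon\le CK^{-2}.$$
This proves the third statement in \eqref{three}.

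\medskip

Now let $\varphi$ be $1$-Lipschitz, and for $1\le j\le K$ put $\varphi_j(x)=\E\varphi(x+\sqrt{j/K}\,Z)$. Differentiating the Gaussian density shows that $\|\varphi_j''\|_\infty$ and $\|\varphi_j'''\|_\infty$ are at most $2K/j$. Write $Y=F_{t_{k+1}}(X)$. Since $u_bX$ has the same law as $X$,
$$\E\varphi_{k+1}(F_{t_k})-\E\varphi_{k+2}(F_{t_{k+1}})=\E\varphi_{k+1}(Y+\Delta)-\E\varphi_{k+1}(Y+K^{-1/2}Z),$$
with $Z$ independent of $X$. Expand both terms on the right to second order about $Y$. By \eqref{three}, their difference is at most $CK^{-1/2}/(k+1)$ in absolute value. At the two ends of the chain,
$$|\E\varphi(F)-\E\varphi_1(F_{t_0})|\le K^{-1/2},\qquad
|\E\varphi_K(F_{t_{K-1}})-\E\varphi(Z)|\le\E|F_{t_{K-1}}|\le K^{-1/2}.$$
Summing over $k$ gives
$$d_W(F,Z)\le CK^{-1/2}\log K\le CK^{-3/7}\le C(m^{-1/5}+\epsilon^{1/7}).\qedhere$$
\end{proof}

The arithmetic input is the following estimate, which is proved in the appendix.

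\begin{lemma}\label{cumulant}
Let $n\ge16$, and let $f_1,\dots,f_4$ be real Schwartz functions on $\R^n$, each bounded in absolute value by a Gaussian function. Then the $Sf_i$ have finite fourth moments, and
$$|\kappa(Sf_1,\dots,Sf_4)|\le C\prod_{i=1}^4\big(\|f_i\|_4+\|\widehat f_i\|_4\big)+C2^{-n/2}\prod_{i=1}^4\|f_i\|_2.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{L2} the left side is bounded, so we may assume that $n$ is large. Let $\phi_\delta(x)=\delta^{-n}e^{-\pi|x|^2/\delta^2}$. The functions $(f*\phi_\delta)\widehat\phi_\delta$ are real, even, of the type in Lemma \ref{cumulant}, and converge to $f$ in $L^2$ as $\delta\to0$. Passing from $f$ to them increases neither $\|f\|_4$ nor $\|\widehat f\|_4$. By \eqref{L2}, we may thus assume that $f$ itself is of this type.

For $w\in\R^{n-1}$, define $u_w\in SL_n(\R)$ by $u_w(x',x_n)=(x'+x_nw,x_n)$. This gives a measure-preserving action of $\R^{n-1}$ on the space of lattices, and $Sf(u_wL)=S(f\circ u_w)(L)$. Let $F$ be $Sf$ divided by its standard deviation.

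The correlation function $R$ of $F$ is continuous, because $w\mapsto f\circ u_w$ is continuous in $L^2$. For $w\ne0$, each integral $\int f(ax)f(b\,u_{sw}x)\,dx$ tends to zero as $s\to\infty$, by dominated convergence. It is also bounded by $|ab|^{-n/2}$, so \eqref{cov} gives $R(sw)\to0$.

Composition with $u_w$ changes none of $\|f\|_2$, $\|f\|_4$ and $\|\widehat f\|_4$. By Lemma \ref{cumulant}, the second hypothesis of Theorem \ref{field} holds with
$$\epsilon=C\big(\|f\|_4+\|\widehat f\|_4\big)^4+C2^{-n/2}.$$
Finally, $\E|F-Sf/\sqrt2|\le C2^{-n/2}$ by \eqref{L2}. The result follows from Theorem \ref{field} with $m=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lindeberg}]
If $s=0$, use \eqref{L2}. Otherwise, choose $\delta_n\to0$ so slowly that the sum of the two integrals in the hypothesis, taken with $\delta=\delta_n$, is $o(\delta_n)$. Define real even functions $g_n$ and $h_n$ by
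$$g_n=f_n\one_{|f_n|>\delta_n},\qquad\widehat h_n=\widehat f_n\one_{|\widehat f_n|>\delta_n}.$$
Then $g_n$ and $\widehat h_n$ tend to zero in both $L^1$ and $L^2$. The function $r_n=f_n-g_n-h_n$ satisfies
$$\|r_n\|_\infty\le\delta_n+\|\widehat h_n\|_1\to0,\qquad\|\widehat r_n\|_\infty\le\delta_n+\|g_n\|_1\to0,$$
and $2\|r_n\|_2^2\to s^2$. Hence $\|r_n\|_4+\|\widehat r_n\|_4\to0$, and Theorem \ref{main} gives $Sr_n\Rightarrow sZ$. By \eqref{L2}, $Sf_n-Sr_n\to0$ in probability.
\end{proof}

\section{Counting lattice points}\label{counting}

In this section the subscript $n$ is dropped. For a set $A$ of volume $V$ we have $N(A)-V=S\one_A$. The normalized indicator is uniformly small when $V$ is large, so the work lies in controlling its Fourier transform.

\subsection{Arbitrary sets}
We use Beckner's sharp Hausdorff--Young inequality \cite{Be}: if $1<p\le2$ and $\frac1p+\frac1q=1$, then
$$\|\widehat f\|_q\le\big(p^{1/p}q^{-1/q}\big)^{n/2}\|f\|_p.$$

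\begin{proof}[Proof of Theorem \ref{sets}]
Let $\sigma^2=V+\vol(A\cap(-A))$ and $f=(\one_A+\one_{-A})/(2\sigma)$. Then $Sf=(N(A)-V)/\sigma$ and $2\|f\|_2^2=1$. Also $\|f\|_\infty\le V^{-1/2}\to0$.

Take $\frac1p=\frac12+r$ and $\frac1q=\frac12-r$, with $r>0$ small. Then $\|f\|_p\le V^r$, and Taylor's theorem gives
$$\log\big(p^{1/p}q^{-1/q}\big)=-2r\log(e/2)+O(r^3).$$
By Beckner's inequality,
$$\|\widehat f\|_q\le\exp\Big(rn\big[\log V^{1/n}-\log(e/2)+O(r^2)\big]\Big).$$
For a small fixed $r$ this tends to zero. Since $\int_{|\widehat f|>\delta}|\widehat f|^2\le\delta^{2-q}\|\widehat f\|_q^q$, Theorem \ref{lindeberg} applies.
\end{proof}

\subsection{Balls}
Two facts about Bessel functions of order $\nu\ge1$ are needed. The first is Landau's bound \cite{La}, which says that $|J_\nu(x)|\le\nu^{-1/3}$ for all $x\ge0$. The second is Debye's approximation (\cite[\S8.41]{Wa}; see \cite{Kr} for a uniform error term). For each $\delta>0$, uniformly in $x\ge(1+\delta)\nu$,
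\begin{equation}\label{debye}
J_\nu(x)=\sqrt{\frac2\pi}\,\frac{\cos\vartheta(x)+O_\delta(1/\nu)}{(x^2-\nu^2)^{1/4}},
\end{equation}
where $\vartheta(x)=\sqrt{x^2-\nu^2}-\nu\arccos(\nu/x)-\pi/4$. Together they give
\begin{equation}\label{bessel}
J_\nu(x)^2\le C\nu^{-2/3}\min(1,\nu/x)\qquad\text{for all }x>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{balls}]
Let $\nu=n/2$ and $a=\min\{1,\frac e2V^{-1/n}\}$. Then $\sigma^2$ is comparable to $Va$, and in particular $\sigma\to\infty$. The Fourier transform of the ball is
$$\widehat{\one_B}(\xi)=\sqrt{V/y}\;J_\nu(x_0y^{1/n}),\qquad y=\V(\xi),\quad x_0=2\pi V^{1/n}\omega_n^{-2/n}.$$
By Stirling's formula, $\nu/x_0=(1+o(1))\frac e2V^{-1/n}$. So \eqref{bessel} gives
\begin{equation}\label{point}
\sigma^{-1}|\widehat{\one_B}(\xi)|\le Cn^{-1/3}y^{-1/2}\max(1,y^{-1/2n}).
\end{equation}

Write $\sigma^{-1}\one_B=f+g$, where $\widehat g=\sigma^{-1}\widehat{\one_B}\,\one_{\V\le1}$. By \eqref{point}, both $\|\widehat g\|_1$ and $\|\widehat f\|_\infty$ are $O(n^{-1/3})$. It follows from \eqref{L1} and \eqref{poisson} that $\E|Sg|\to0$. Also $\|f\|_\infty\le\sigma^{-1}+\|\widehat g\|_1\to0$. By Theorem \ref{lindeberg}, it remains only to show that $2\|f\|_2^2\to1$.

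By Plancherel's theorem, $\sigma^2\|f\|_2^2=V\,I(x_0)$, where
$$I(x_0)=2\nu\int_{x_0}^\infty J_\nu(x)^2\,\frac{dx}x,\qquad I(0)=1.$$
If $x_0\ge(1+\delta)\nu$, then \eqref{debye} gives
$$I(x_0)=\frac{2\nu}\pi\int_{x_0}^\infty\frac{1+\cos2\vartheta(x)+O_\delta(1/\nu)}{x\sqrt{x^2-\nu^2}}\,dx.$$
The constant term contributes $\frac2\pi\arcsin(\nu/x_0)$. Since $\vartheta'(x)=\sqrt{x^2-\nu^2}/x$, an integration by parts bounds the contribution of $\cos2\vartheta$ by $C\nu/(x_0^2-\nu^2)$. Thus
$$I(x_0)=\big(1+O_\delta(1/\nu)\big)\frac2\pi\arcsin(\nu/x_0).$$
If instead $x_0<(1+\delta)\nu$, then $I((1+\delta)\nu)\le I(x_0)\le1$. Letting $n\to\infty$ and then $\delta\to0$, we conclude that $I(x_0)=(1+o(1))\frac2\pi\arcsin a$ along any sequence of volumes. This is the required statement.
\end{proof}

\section{The Epstein zeta function}\label{epstein}

Formally $\zeta_L(z)$ is the sum of $\V^{-z}$ over $L$, but on the critical line $\V^{-z}$ just fails to be square integrable at both $0$ and $\infty$. As in the classical approximate functional equation, the remedy is to separate the short vectors of $L$ and of $L^*$.

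For $0<\Re z<1$, the Fourier transform of $|x|^{-nz}$ as a tempered distribution is classical. In our normalization it reads
\begin{equation}\label{riesz}
\F(\V^{-z})=\gamma(z)\V^{z-1},\qquad
\gamma(z)=\omega_n^{1-2z}\pi^{n(z-1/2)}\frac{\Gamma(n(1-z)/2)}{\Gamma(nz/2)}.
\end{equation}
Hence $\gamma(\frac12+i\tau)=e^{-i\Theta(\tau)}$, where $\Theta$ is the odd function
$$\Theta(\tau)=2\,\Im\log\Gamma\Big(\frac n4+\frac{in\tau}2\Big)-2\tau\log\Gamma\Big(\frac n2+1\Big).$$
Stirling's formula gives, uniformly in $\tau\in\R$,
\begin{equation}\label{phase}
\Theta'(\tau)=U(\tau)+O(\log n),\qquad\Theta''(\tau)=O(n).
\end{equation}

\begin{lemma}\label{split}
For each $z=\frac12+i\tau$ there is a radial Schwartz function $f_\tau$ such that
\begin{enumerate}
\item $\E|\zeta_L(z)-Sf_\tau(L)|\le C$;
\item $\|f_\tau\|_\infty\le4$ and $\|\widehat f_\tau\|_\infty\le4$;
\item $\|f_\tau-k_\tau\|_2^2\le C\sqrt n$, where $k_\tau=\V^{-z}\one_{\{0\le\log\V\le U(\tau)\}}$.
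\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth nonincreasing function $\chi_0$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $\chi=\chi_0\circ\V$, and for $z\in\C$ let $h_z=(1-\chi)\V^{-z}$. Repeated integration by parts shows that, away from the origin, $\widehat h_z$ is a smooth function which is entire in $z$. It decays rapidly at infinity together with its derivatives, locally uniformly in $z$. For $\Re z>1$, Poisson summation gives
$$\zeta_L(z)=\sum_{v\in L\setminus\{0\}}(\chi\V^{-z})(v)+\int h_z+\sum_{\xi\in L^*\setminus\{0\}}\widehat h_z(\xi).$$
The middle term is $(1-z)^{-1}\int\chi_0'(y)y^{1-z}dy$, and for $\Re z<1$ this expression equals $-\int\chi\V^{-z}$. So on the critical line, analytic continuation gives
$$\zeta_L(z)=Sg_1(L)+\sum_{\xi\in L^*\setminus\{0\}}\widehat h_z(\xi),\qquad g_1=\chi\V^{-z}.$$

Put $g_2=\gamma(z)\chi\V^{z-1}$ and $f=f_\tau=h_z-\widehat g_2$. All these functions are even, so \eqref{riesz} gives
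$$\widehat f=\widehat h_z-g_2=\gamma(z)h_{1-z}-\widehat g_1.$$
The last expression shows that $\widehat f$ is smooth, and the middle one that it decays rapidly with its derivatives. Thus $f$ is a Schwartz function. Since $\int\widehat f=f(0)=-\int g_2$, we obtain from \eqref{poisson} that
$$\zeta_L(z)=Sg_1(L)+Sg_2(L^*)+Sf(L).$$
Both $\|g_1\|_1$ and $\|g_2\|_1$ are at most $\int_0^2y^{-1/2}dy<3$, while $|h_z|$ and $|h_{1-z}|$ are at most $1$. In view of \eqref{L1}, this proves (1) and (2).

For (3), define the Mellin transform of a radial function by
$$\widetilde h(\lambda)=\int h\,\V^{-1/2+i\lambda}\,dx,\qquad\text{so that}\quad\|h\|_2^2=\frac1{2\pi}\int_\R|\widetilde h(\lambda)|^2\,d\lambda.$$
Let $D=\frac1n\,x\cdot\nabla$. For radial Schwartz functions $h$, integration by parts and \eqref{riesz} give
$$\widetilde{Dh}(\lambda)=-(\tfrac12+i\lambda)\widetilde h(\lambda),\qquad\widetilde{\F h}(\lambda)=e^{i\Theta(\lambda)}\widetilde h(-\lambda).$$
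Let $\psi(u)=-e^u\chi_0'(e^u)$, which is a probability density on $[0,\log2]$, and let $\Psi(\beta)=\int\psi(u)e^{i\beta u}du$. Using $D\chi=-\psi(\log\V)$ and $D\F=-\F(D+1)$, we find
$$(D+z)f=\psi(\log\V)\V^{-z}-\gamma(z)\F\big[\psi(\log\V)\V^{z-1}\big].$$
Taking Mellin transforms at $\lambda=\tau+\beta$ gives
$$-i\beta\,\widetilde f(\tau+\beta)=\Psi(\beta)-e^{i(\Theta(\tau+\beta)-\Theta(\tau))}\Psi(-\beta).$$
On the other hand, $-i\beta\,\widetilde k_\tau(\tau+\beta)=1-e^{iU(\tau)\beta}$. We have $|\Psi(\beta)|\le1$ and $|\Psi(\beta)-1|\le|\beta|$. So by \eqref{phase}, the two right-hand sides differ by at most $C\min(1,|\beta|\log n+n\beta^2)$. Therefore
$$\|f-k_\tau\|_2^2\le C\int_{|\beta|\le n^{-1/2}}(\log^2n+n^2\beta^2)\,d\beta+C\int_{|\beta|>n^{-1/2}}\frac{d\beta}{\beta^2}\le C\sqrt n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
By the Cram\'er--Wold device, it suffices to treat real linear combinations. For the first part, fix $t_1,\dots,t_r\in\R$ and $\alpha_1,\dots,\alpha_r\in\C$, and let
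$$f=(2n)^{-1/2}\,\Re\sum_j\alpha_jf_{t_j/n}.$$
By Lemma \ref{split}, the corresponding combination of values of $\zeta_L$ differs from $Sf$ by a term tending to zero in probability, and $\|f\|_\infty+\|\widehat f\|_\infty\to0$. Since $U(t_j/n)=n(1-\log2)+o(1)$, part (3) of the lemma gives
$$2\|f\|_2^2\longrightarrow\int_0^{1-\log2}\Big(\Re\sum_j\alpha_je^{-it_ju}\Big)^2du.$$
This is the variance of the same combination of the stochastic integrals, so Theorem \ref{lindeberg} gives the result.

For the second part, write $\tau=\tau_n$ and $U=U(\tau)\ge n(1-\log2)$. Let $f=U^{-1/2}\,\Re(\alpha f_\tau)$ with $|\alpha|=1$. The same argument applies, and now
$$2\|f\|_2^2=\frac2U\int_0^U\big(\Re\,\alpha e^{-i\tau u}\big)^2du+o(1)=1+O\Big(\frac1{U|\tau|}\Big)+o(1)\longrightarrow1.\qedhere$$
\end{proof}

\section{Appendix}

Here we prove \eqref{cov} and Lemma \ref{cumulant}. The starting point is the mean value formula of Siegel and Rogers \cite{Si,R55,Sc}. For $1\le r<n$ and any Borel function $\rho\ge0$ on $(\R^n)^r$,
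\begin{equation}\label{rogers}
\E\sum\rho(v_1,\dots,v_r)=\int_{(\R^n)^r}\rho,
\end{equation}
where the sum is over linearly independent $r$-tuples in $L$.

Let $v_1,\dots,v_k$ be nonzero vectors of $L$, with $k<n$. The row space $W\subset\R^k$ of the matrix $(v_1,\dots,v_k)$ is a rational subspace which lies in no coordinate hyperplane. Let $r=\dim W$. Take a basis of $W\cap\Z^k$ as the rows of a matrix, and call its columns $a_1,\dots,a_k$. They are nonzero and generate $\Z^r$. The tuples with row space $W$ are therefore exactly those of the form $(Ya_1,\dots,Ya_k)$, where $Y$ is an $n\times r$ matrix with linearly independent columns in $L$. By \eqref{rogers},
\begin{equation}\label{moments}
\E\prod_{i=1}^k\sum_{v\in L\setminus\{0\}}f_i(v)=\sum_WT_W,\qquad T_W=\int\prod_{i=1}^kf_i(Ya_i)\,dY.
\end{equation}
This holds for nonnegative $f_i$, and in general when the series for the $|f_i|$ converges.

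Each $W$ is uniquely a direct sum of indecomposable subspaces supported on disjoint sets of coordinates, and $T_W$ factors accordingly. By the relation between moments and cumulants, $\kappa(Sf_1,\dots,Sf_k)$ is thus, for $k\ge2$, the sum of $T_W$ over indecomposable $W$. For $k=2$ these are the lines spanned by vectors $(a,b)$ with $ab\ne0$, which gives \eqref{cov}.

\begin{proof}[Proof of Lemma \ref{cumulant}]
For $k=4$ there are four types of indecomposable subspace. We use repeatedly that $\sum_{j\ne0}|j|^{-n/4}\le C$.

\smallskip
\emph{Dimension one.} Here the $a_i$ are nonzero integers. H\"older's inequality gives $|T_W|\le\prod|a_i|^{-n/4}\|f_i\|_4$. These terms contribute at most $C\prod\|f_i\|_4$.

\smallskip
\emph{Dimension three.} Here $W=b^\perp$ for a primitive $b\in\Z^4$. All $b_i$ are nonzero, since otherwise $W$ would split. Choose $c\in\Z^4$ with $b\cdot c=1$. The change of variables $v_i=Ya_i+c_iy$ is unimodular, and $\sum b_iv_i=y$. Hence the function $y\mapsto\int\prod f_i(Ya_i+c_iy)\,dY$ has Fourier transform $\prod\widehat f_i(b_i\xi)$. Evaluating it at $y=0$ gives
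$$T_W=\int\prod_i\widehat f_i(b_i\xi)\,d\xi.$$
As before, these terms contribute at most $C\prod\|\widehat f_i\|_4$.

\smallskip
In dimension two, $W$ is determined by its Pl\"ucker coordinates $p_{ij}=\det(a_i,a_j)$. If the $a_i$ lie on only two lines then $W$ splits, so at most one pair of them is parallel.

\smallskip
\emph{Dimension two, no parallel pair.} The Cauchy--Schwarz inequality gives
$$|T_W|\le|p_{12}p_{34}|^{-n/2}\prod\|f_i\|_2,$$
and likewise for the other two pairings. Let $P$ be the largest of $|p_{12}p_{34}|$, $|p_{13}p_{24}|$ and $|p_{14}p_{23}|$. The relation $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$ among nonzero integers forces $P\ge2$. Since $1\le|p_{ij}|\le P$, at most $(2P)^6$ subspaces have a given value of $P$. For $n\ge16$, the contribution is at most
$$\sum_{P\ge2}(2P)^6P^{-n/2}\prod\|f_i\|_2\le C2^{-n/2}\prod\|f_i\|_2.$$

\smallskip
\emph{Dimension two, one parallel pair.} Suppose $a_1$ and $a_2$ are parallel; the other five cases are symmetric. After a change of basis of $\Z^2$,
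$$a_1=(c_1,0),\quad a_2=(c_2,0),\quad a_3=(d_3,b_3),\quad a_4=(d_4,b_4).$$
The five integers $c_1,c_2,b_3,b_4,p_{34}$ are nonzero. They determine the Pl\"ucker coordinates, and hence $W$. We have $T_W=\int f_1(c_1x)f_2(c_2x)H(x)\,dx$, where by Parseval's formula
$$H(x)=\int f_3(d_3x+b_3y)f_4(d_4x+b_4y)\,dy=\int\widehat f_3(b_4\xi)\widehat f_4(-b_3\xi)e^{2\pi ip_{34}x\cdot\xi}\,d\xi.$$
Thus $\|H\|_2\le|p_{34}|^{-n/2}|b_3b_4|^{-n/4}\|\widehat f_3\|_4\|\widehat f_4\|_4$, and
$$|T_W|\le|c_1c_2b_3b_4p_{34}|^{-n/4}\|f_1\|_4\|f_2\|_4\|\widehat f_3\|_4\|\widehat f_4\|_4.$$
These terms contribute at most $C\|f_1\|_4\|f_2\|_4\|\widehat f_3\|_4\|\widehat f_4\|_4$.

\smallskip
Adding the four contributions gives the stated bound, once absolute convergence is justified. For $k=3$ the indecomposable subspaces have dimension or codimension one, and the first two arguments above apply with $L^3$ norms. So when the $f_i$ are Gaussian functions, the series \eqref{moments} converges for every $k\le4$. Its terms are then positive, and the $f_i$ in the lemma are dominated by Gaussians. Hence the fourth moments are finite and all the series above converge absolutely.
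\end{proof}

\end{document}
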